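\documentclass[a4paper,11pt]{article}
\usepackage{natbib,amsmath,amssymb,amsthm,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\mathrm{tr}}

\title{A logarithmic lower bound \\ for near neighbor search in general norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\vspace{-0.6in}
\begin{abstract}
Randomized search trees of nearly linear size solve the near neighbor problem in every $d$-dimensional normed space with approximation $O(\log d)$. The largest lower bound known for any norm has been the $\Omega(\log\log d)$ bound for $\ell_{\infty}$. We close this exponential gap. For the operator norm on matrices, we prove that randomized, data dependent search trees with approximation $c$ and query cost $n^{1-\Omega(1)}$ on $n$ points must have size $n^{d^{\Omega(1/c)}}$. Polynomial size therefore forces $c = \Omega(\log d)$. For the Schatten-$p$ norm with $p \leq \log d$, we obtain the optimal bound $c = \Omega(p)$. A lower bound of $d^{\Omega(1/c)}$ probes follows for arbitrary data structures of polynomial size. The hard instances are spatial ranks, with respect to the trace norm, of two interlaced samples of Wishart matrices. These two ranks are always close to each other, and yet they are nearly independent.
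\vspace{0.1in} \\
\textbf{Keywords}: {decision trees, hypercontractivity, near neighbor search, operator norm, Schatten norms, spatial rank, Wishart matrices.}
\end{abstract}

\section{Introduction}
\label{s1}
In the $(c,r)$-near neighbor problem, $n$ points of a $d$-dimensional normed space are to be stored so that, for any query lying within distance $r$ of one of them, we can find a stored point within distance $cr$ of the query. The aim is to make the approximation $c$ small while keeping the space polynomial and the query cost sublinear in $n$ (see, e.g., the survey by \citet{AIR18}). For $\ell_{1}$ and $\ell_{2}$, a constant approximation was obtained by \citet{IM98}. For $\ell_{\infty}$, \citet{Ind01} constructed decision trees with approximation $O(\log\log d)$, and \citet{ANNRW17} achieved a power of $\log\log n$ for all symmetric norms. For arbitrary norms, \citet{ANNRW18a} obtained approximation $O(\log d)$ using a collection of randomized decision trees, when computation is free and only the accesses to memory are counted. \citet{ANNRW18b} gave a time efficient structure with approximation $d^{o(1)}$. For the Schatten-$p$ norms of matrices, approximation $O(p)$ is available (see \citet{ANNRW18a} and \citet{KNT21}). The same bound for $\ell_{p}$ has since been improved by \citet{Bao25} and \citet{AS25}. In the opposite direction, \citet{ACP08} proved that decision trees for $\ell_{\infty}$ need approximation $\Omega(\log\log d)$, and \citet{KP12} extended this to randomized structures using the metric expansion method of \citet{PTW10}. To our knowledge, no larger lower bound has been proved for any norm.

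It has thus remained open whether $\ell_{\infty}$ is essentially the hardest norm, or whether the approximation $O(\log d)$ is the best possible in general. The usual obstruction of order $\log d$ does not decide this question. It comes from expander graphs, and it shows that the embedding theorem behind the upper bound is sharp (see \citet{Naor21}). However, those graphs are placed in $\ell_{\infty}$, where the trees of \citet{Ind01} do exponentially better. A lower bound must come from some other norm, and it must allow trees that depend on the data, make unbalanced splits and store points many times.

We prove such a bound by using sums of nested random projections, which can be written in the form of the spatial ranks that \citet{CC14} employed to extend the Wilcoxon--Mann--Whitney test to Banach spaces. Their idea is to replace an observation by the derivative of the norm at that observation. Averages of these derivatives lie in the unit ball of the dual space however large the observations are, they respect the isometries of the space, and they can be analyzed through an orthogonal decomposition. In Section \ref{s2}, we state these notions for the trace norm, whose dual is the operator norm, and construct two rank matrices that are close but nearly independent. In Section \ref{s3}, we deduce lower bounds for search trees and for general data structures. In Section \ref{s4}, we compare these with the known upper bounds and find that the optimal approximation for search trees in general norms is of order $\log d$. Like the bounds for $\ell_{\infty}$ mentioned above, this conclusion concerns a model of data structures, and its scope is discussed there. All proofs are given in the Appendix.

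\section{The construction and the properties of the rank matrices}
\label{s2}
Let ${\cal S}_{p}^{N}$ be the space of real symmetric $N \times N$ matrices with the Schatten norm $\|{\bf x}\|_{p}$, which is the $\ell_{p}$ norm of the eigenvalues of ${\bf x}$. Its dimension is $d = N(N+1)/2$. The cases $p = 1$ and $p = \infty$ give the trace norm and the operator norm, and these are dual to each other. We also write $\|\cdot\|_{\infty}$ for the operator norm of any linear map between Euclidean spaces. In a Banach space, \citet{CC14} define the spatial sign $SGN_{\bf x}$ as the G\^ateaux derivative of the norm at ${\bf x}$, and the spatial rank of ${\bf x}$ with respect to a sample as the average of $SGN_{{\bf x} - {\bf W}}$ over the members ${\bf W}$ of the sample. For the trace norm and an invertible ${\bf x}$, the matrix $SGN_{\bf x}$ is obtained from ${\bf x}$ by replacing each eigenvalue with its sign. We use the same formula for a singular ${\bf x}$, with $sign(0) = 0$, which amounts to taking the symmetric derivative of the norm. In particular, the spatial sign of a nonnegative definite matrix is the orthogonal projection onto its range.

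Fix integers $m \geq 1$, $K \geq 2$ and $R \geq 2$ with $mK^{2R} \leq N$. Put $m_{0} = 0$ and $m_{i} = mK^{i-1}$ for $1 \leq i \leq 2R$. Let ${\bf G}$ be an $N \times m_{2R}$ matrix with independent $N(0,1)$ entries and columns ${\bf g}_{1},{\bf g}_{2},\ldots$, and consider the Wishart matrices ${\bf W}_{i} = \sum_{l \leq m_{i}} {\bf g}_{l}{\bf g}_{l}^{T}$. They increase with $i$ in the order $\preceq$ of nonnegative definite matrices. Hence ${\bf W}_{1},{\bf W}_{3},\ldots,{\bf W}_{2R-1}$ and ${\bf W}_{2},{\bf W}_{4},\ldots,{\bf W}_{2R}$ are two interlaced samples of size $R$. We define
\begin{equation}
{\bf X} = \sum_{k=1}^{R} SGN_{{\bf W}_{2k-1}}, \qquad {\bf Y} = \sum_{k=1}^{R} SGN_{{\bf W}_{2k}}. \label{eq:XY}
\end{equation}
Apart from the factor $-R$, these are the spatial ranks of the origin with respect to the two samples. Later, ${\bf X}$ will be a data point and ${\bf Y}$ will be a query. On the real line, the ranks of a point in two interlaced samples differ by at most one. Our first theorem shows that this persists for matrices, whereas the ranks computed from independent samples differ by a multiple of $R$.

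\begin{theorem} \label{thm1}
Let $1 \leq p \leq \infty$, $K \geq 98$ and $K^{2R} \leq 2^{p}$, and put $r_{0} = m_{2R}^{1/p}$. Then, we have the following. \\
(a) Almost surely, $\|{\bf Y} - {\bf X}\|_{p} \leq r_{0}$. \\
(b) If ${\bf X}'$ is distributed as ${\bf X}$ and is independent of ${\bf Y}$, then $\|{\bf Y} - {\bf X}'\|_{p} \geq Rr_{0}/4$ with probability at least $1 - 2e^{-m}$.
\end{theorem}

The next theorem is the main step of the paper. It says that the closeness of ${\bf X}$ and ${\bf Y}$ can hardly be detected by any pair of events that are not exponentially rare.

\begin{theorem} \label{thm2}
Put $\theta = 4K^{-1/16}$ and $\tau = 6Re^{-m/8}$, and assume that $\theta \leq 1/2$. Then, for all Borel sets $A$ and $B$ of matrices,
\[
P({\bf X} \in B, {\bf Y} \in A) \leq \{P({\bf X} \in B)P({\bf Y} \in A)\}^{1/(1+\theta)} + \tau.
\]
\end{theorem}

Without $\tau$, this is the inequality satisfied by two Gaussian vectors with correlation $\theta$. The important feature is that $\theta$ does not depend on $R$. We may take $K$ to be a large constant, $m$ about $N^{1/2}$ and $R$ of order $\log N$, and then the near and the far distances in the operator norm have a ratio of order $\log d$. The theorem would be false if the ranges of the ${\bf W}_{i}$'s were random coordinate subspaces, i.e., for the analogous construction in $\ell_{\infty}$. There, the event that a given coordinate vector lies in the top eigenspace of ${\bf X}$ has probability $m/N$, and it implies the same event for ${\bf Y}$, which has probability $Km/N$. Our proof uses the invariance of the spatial signs under rotations of the ${\bf g}_{l}$'s. We work with the Hermite decomposition, which is a Gaussian refinement of the Hoeffding decomposition used by \citet{CC14}. The closest earlier result that we know of is due to \citet{KR11}, who used hypercontractivity to study a random vector lying in a random subspace.

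\section{Lower bounds for different data structures}
\label{s3}
We first describe the model. A {\it search tree} for the data ${\bf x}_{1},\ldots,{\bf x}_{n}$ is a finite rooted tree in which the children of each node are numbered $1,2,\ldots$. Each internal node has a binary string as its label, and each leaf holds the index of one data point. The {\it transcript} of an internal node is the sequence of labels and child numbers on the path from the root to that node, including its own label. A {\it search tree scheme} consists of a map from datasets to search trees and a query rule. The rule does not depend on the data, and it assigns a set of child numbers to each pair consisting of a query and a transcript. A query ${\bf y}$ visits the root, and at every internal node that it visits, it goes on to all the children selected by the rule. The search succeeds if some visited leaf holds a point within distance $cr$ of ${\bf y}$. Both the tree and the rule may depend on a common random seed, and no computation is charged.

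The scheme solves the $(c,r)$-near neighbor problem if, for every dataset and every query within distance $r$ of a data point, the search succeeds with probability at least $2/3$. It has {\it size} $S$ if its trees have at most $S$ nodes. It has {\it path length} $b \geq 1$ if all transcripts have at most $b$ bits in some fixed encoding. It has {\it cost} $t \geq 1$ if the expected number of visited nodes is at most $t$ for every dataset and every query that is farther than $cr$ from all the data points. We do not restrict the cost of other queries.

A decision tree is the special case in which the rule selects one child at a time. A collection of trees is obtained by adding a root, and a lookup in a perfect hash table is a path of constant length. So, the model covers locality sensitive hashing, its data dependent versions, the list-of-points model of \citet{ALRW17}, and the trees of \citet{Ind01}, \citet{ANNRW18a} and \citet{KNT21}. Some bound on $b$ is necessary, since the whole dataset could otherwise be written at the root. A similar restriction on the description of hash functions was used by \citet{AR16}. Throughout, $\gamma = 1/3000$, and $\log$ without a subscript is the natural logarithm. We have not tried to optimize the constants.

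\begin{theorem} \label{thm3}
Let $1 \leq p \leq \infty$, $q = \min\{p,\log_{2} N\}$, $1 \leq c \leq \gamma q$ and $0 < \delta < 1$. Assume that $400^{2/\delta} \leq n \leq \exp(N^{1/3})$. Then, there is an $r > 0$ such that every search tree scheme solving the $(c,r)$-near neighbor problem for $n$ points in ${\cal S}_{p}^{N}$ with $bt \leq n^{1-\delta}$ satisfies
\[
\log S \ \geq \ \delta\, 2^{\gamma q/c} \log n.
\]
This holds even if the entries of the data and the queries are rational numbers with $O(\log N)$ bits.
\end{theorem}

For real inputs, the value of $r$ is immaterial because of scaling. For the operator norm, the theorem gives $S \geq n^{\delta N^{\gamma/c}}$. When the paths are described by $n^{o(1)}$ bits, this applies to every cost $t \leq n^{1-\epsilon}$ with a fixed $\epsilon > 0$. The general plan of passing from an expansion property like Theorem \ref{thm2} to a lower bound is that of \citet{PTW10}. We give a direct argument, which handles data dependent trees with many simultaneous search paths.

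The theorem also has a consequence for data structures of any form. In the cell probe model, the memory consists of $s$ cells of $w$ bits each. The query algorithm reads at most $T$ cells, chosen adaptively and possibly at random, and then reports the index of a data point.

\begin{theorem} \label{thm4}
Let $p$, $q$, $c$ and $r$ be as in Theorem \ref{thm3}, and fix $C \geq 1$. Suppose that $n_{0}(C) \leq n \leq \exp(N^{1/3})$, where $n_{0}(C)$ is a sufficiently large constant. Then, every cell probe data structure that solves the $(c,r)$-near neighbor problem in ${\cal S}_{p}^{N}$ with probability $2/3$, and has $s \leq n^{C}$ and $w \leq n^{1/4}$, satisfies
\[
T \ \geq \ \min\left\{n^{1/10}, \ \frac{2^{\gamma q/c}}{2C+4}\right\}.
\]
\end{theorem}

Thus, when $n \geq d$, any constant approximation in the operator norm with polynomial space needs $d^{\Omega(1)}$ probes. For sufficiently large $n$, this is so even if each cell is large enough to hold a data point.

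\section{Optimal approximations for different norms}
\label{s4}
We now specialize to schemes of polynomial size and compare the result with the known constructions.

\begin{theorem} \label{thm5}
Fix $C \geq 1$ and $0 < \delta < 1$, and consider search tree schemes with $S \leq n^{C}$ and $bt \leq n^{1-\delta}$ that solve the $(c,r)$-near neighbor problem for every $r$. Then, we have the following. \\
(a) In ${\cal S}_{p}^{N}$, if $400^{2/\delta} \leq n \leq \exp(N^{1/3})$, then $c \geq \gamma\min\{p,\log_{2} N\}/\log_{2}(2C/\delta)$. \\
(b) For every sufficiently large $d$, there is a norm on $\R^{d}$ for which $c \geq \gamma\log_{2} d/\{2\log_{2}(2C/\delta)\}$ whenever $400^{2/\delta} \leq n \leq \exp(d^{1/6})$.
\end{theorem}

For every norm on $\R^{d}$ and every $\epsilon \in (0,1)$, \citet{ANNRW18a} obtain approximation $O(\epsilon^{-2}\log d)$ with space $d^{O(1)}n^{1+\epsilon}$ and $d^{O(1)}n^{\epsilon}$ probes. For ${\cal S}_{p}^{N}$ with $p \geq 2$, \citet{KNT21} obtain approximation $O(p/\epsilon)$ with space $d^{O(1)}n^{1+\epsilon}\log n$ and query time $d^{O(1)}n^{\epsilon}\log n$. Both structures are collections of randomized decision trees, whose paths are described by a number of bits polynomial in $d$ and $\log n$. They meet the requirements of Theorem \ref{thm5} when $n$ is superpolynomial in $d$. Hence, for $d^{\omega(1)} \leq n \leq \exp(d^{1/6})$, the best approximation attainable by search trees of polynomial size and cost $bt \leq n^{1-\delta}$ is $\Theta(\log d)$ for the hardest $d$-dimensional norm. It is $\Theta(\min\{p,\log N\})$ for ${\cal S}_{p}^{N}$ with $2 \leq p \leq \infty$.

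The results also separate the matrix norms from their commutative counterparts. For $\ell_{\infty}$ and $c$ above a constant, the trees of \citet{Ind01} have space exponent $(\log d)^{O(1/c)}$, whereas the exponent for the operator norm is at least $d^{\Omega(1/c)}$. For $\ell_{p}$, \citet{Bao25} obtain a space exponent that grows linearly with $p/c$, whereas the exponent for search trees in ${\cal S}_{p}^{N}$ grows exponentially with $p/c$ as long as $p \leq \log_{2} N$.

We do not prove that approximation $o(\log d)$ is impossible for all data structures with polynomial space and query time $d^{O(1)}n^{\epsilon}$. Such a statement would need a cell probe lower bound far beyond those known for any explicit static problem. For unrestricted data structures, our result is Theorem \ref{thm4}.

\section*{Appendix -- Proofs of the theorems}
We shall use the following standard estimate twice. If ${\bf U}$ is a Haar distributed $k' \times k'$ orthogonal matrix and ${\bf D}$ is an orthogonal projection of rank $k$, then
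\begin{equation}
P\{\|{\bf D}{\bf U}{\bf D}\|_{\infty} > 7(k/k')^{1/2}\} \leq 2e^{-k}. \label{eq:corner}
\end{equation}
Indeed, the unit sphere of the range of ${\bf D}$ has a $(1/4)$-net with at most $9^{k}$ points, and $\|{\bf D}{\bf U}{\bf D}\|_{\infty}$ is at most twice the maximum of $|{\bf u}^{T}{\bf U}{\bf v}|$ over ${\bf u}$ and ${\bf v}$ in this net (see, e.g., Section $4.4$ in \citet{Ver18}). For unit vectors, $P(|{\bf u}^{T}{\bf U}{\bf v}| > a) \leq 2e^{-k'a^{2}/2}$ (see, e.g., Lemma $2.2$ in \citet{Ball97}). Taking $a^{2} = 12k/k'$ gives \eqref{eq:corner}, because $2\sqrt{12} < 7$ and $81^{k}e^{-6k} \leq e^{-k}$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Write $\Pi_{i} = SGN_{{\bf W}_{i}}$. This is the projection onto the span of the first $m_{i}$ columns of ${\bf G}$. Almost surely, it has rank $m_{i}$, and $\Pi_{1} \preceq \Pi_{2} \preceq \cdots \preceq \Pi_{2R}$.

(a) The matrices $\Pi_{2k} - \Pi_{2k-1}$ are projections with mutually orthogonal ranges. So, their sum ${\bf Y} - {\bf X}$ is a projection of rank at most $m_{2R}$, and its norm is at most $r_{0}$.

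(b) We may assume that ${\bf X}'$ is constructed from an independent copy of ${\bf G}$, with projections $\Pi_{i}'$. Then, $\Pi_{2R-1}$ and $\Pi_{2R-1}'$ are independent and uniformly distributed projections, whose common rank lies between $m$ and $N/K$. By \eqref{eq:corner}, we have $\|\Pi_{2R-1}\Pi_{2R-1}'\|_{\infty}^{2} \leq 49/K \leq 1/2$ with probability at least $1 - 2e^{-m}$. Since $\Pi_{2} \preceq \Pi_{2R-1}$ and ${\bf X}' \preceq R\Pi_{2R-1}'$, on this event we get
\[
\tr(\Pi_{2}{\bf X}') \leq R\,\tr(\Pi_{2}\Pi_{2R-1}'\Pi_{2}) \leq Rm_{2}/2.
\]
On the other hand, $\tr(\Pi_{2}{\bf Y}) = Rm_{2}$. H\"older's inequality for the Schatten norms now yields $Rm_{2}/2 \leq \tr\{\Pi_{2}({\bf Y} - {\bf X}')\} \leq m_{2}^{1-1/p}\|{\bf Y} - {\bf X}'\|_{p}$. Finally, $m_{2}^{1/p} = r_{0}K^{-(2R-2)/p} \geq r_{0}/2$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\ell = m_{2R}$, and divide the column indices $1,\ldots,\ell$ into the cells $C_{i} = \{m_{i-1}+1,\ldots,m_{i}\}$, $1 \leq i \leq 2R$. For $i < 2R$, we have
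\begin{equation}
|C_{i}| \geq m \quad \mbox{and} \quad |C_{i}| \leq K^{-1}|C_{i} \cup C_{i+1}|. \label{eq:cells}
\end{equation}
We first prove an estimate for invariant tensors and then apply it to the Hermite components of the two events.

Let ${\cal I}$ be either ${\cal I}_{e} = \{2,4,\ldots,2R-2\}$ or ${\cal I}_{o} = \{1,3,\ldots,2R-1\}$. The blocks $C_{i} \cup C_{i+1}$, $i \in {\cal I}$, are disjoint. Let ${\cal O}({\cal I})$ be the group of $\ell \times \ell$ orthogonal matrices that act by an arbitrary orthogonal map on the coordinates in each of these blocks and fix all other coordinates. Let ${\bf D}$ be the projection of $\R^{\ell}$ onto the coordinates in $\bigcup_{i \in {\cal I}} C_{i}$. For $j \geq 1$, consider the Euclidean space ${\cal H}_{j} = (\R^{N})^{\otimes j} \otimes (\R^{\ell})^{\otimes j}$. Each of its standard basis vectors has $j$ row indices and $j$ column indices. Let $M_{\cal I}$ be the projection of ${\cal H}_{j}$ onto the span of those basis vectors for which at least $j/2$ of the column indices, counted with multiplicity, lie in $\bigcup_{i \in {\cal I}} C_{i}$. We call ${\bf F} \in {\cal H}_{j}$ invariant under ${\cal O}({\cal I})$ if $({\bf I} \otimes {\bf U}^{\otimes j}){\bf F} = {\bf F}$ for all ${\bf U} \in {\cal O}({\cal I})$. We claim that every such ${\bf F}$ satisfies
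\begin{equation}
\|M_{\cal I}{\bf F}\| \leq \{(\theta/2)^{j} + \tau/2\}\|{\bf F}\|. \label{eq:claim}
\end{equation}

To prove this, assume that $\|{\bf F}\| = 1$. For $J \subseteq \{1,\ldots,j\}$ and an $\ell \times \ell$ matrix ${\bf L}$, let ${\bf L}_{J}$ be the operator on ${\cal H}_{j}$ that applies ${\bf L}$ to the factors $\R^{\ell}$ in the positions $J$ and leaves the other factors unchanged. Let $|J| = k$, and let ${\bf U}$ and ${\bf U}'$ be independent and Haar distributed on ${\cal O}({\cal I})$. By invariance,
\[
\langle {\bf F},{\bf D}_{J}{\bf F}\rangle = \langle {\bf F},\Lambda{\bf F}\rangle \leq \|\Lambda\|_{\infty}, \quad \mbox{where } \Lambda = E\{({\bf U}{\bf D}{\bf U}^{T})_{J}\}.
\]
The operator $\Lambda$ is self-adjoint, the operator norm is multiplicative on tensor products, and ${\bf U}^{T}{\bf U}'$ is again Haar distributed. Therefore,
\[
\|\Lambda\|_{\infty}^{2} = \|\Lambda^{2}\|_{\infty} \leq E\|({\bf U}{\bf D}{\bf U}^{T}{\bf U}'{\bf D}{\bf U}'^{T})_{J}\|_{\infty} = E\|{\bf D}{\bf U}{\bf D}\|_{\infty}^{k}.
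\]
The matrix ${\bf D}{\bf U}{\bf D}$ is a contraction, and it is block diagonal with at most $R$ nonzero blocks. Applying \eqref{eq:corner} and \eqref{eq:cells} to each block, we see that its norm is at most $\beta = 7K^{-1/2}$ outside an event of probability $2Re^{-m}$. Thus,
\begin{equation}
\langle {\bf F},{\bf D}_{J}{\bf F}\rangle \leq (\beta^{k} + 2Re^{-m})^{1/2}. \label{eq:slots}
\end{equation}

Now let $u = \lceil j/2 \rceil$ and $k = \min\{u,\lceil m/8 \rceil\}$. The operators $M_{\cal I}$ and ${\bf D}_{J}$ are diagonal projections in the standard basis, and a basis vector fixed by $M_{\cal I}$ is fixed by ${\bf D}_{J}$ for at least $\binom{u}{k}$ sets $J$ of size $k$. So, $M_{\cal I} \preceq \binom{u}{k}^{-1}\sum_{|J| = k} {\bf D}_{J}$. Also, $\binom{j}{k}/\binom{u}{k} \leq (ej/k)^{k}(k/u)^{k} \leq (2e)^{k}$. Since $(2e)^{2} < 30$, it follows from \eqref{eq:slots} that
\[
\|M_{\cal I}{\bf F}\|^{4} = \langle {\bf F},M_{\cal I}{\bf F}\rangle^{2} \leq (30\beta)^{k} + 2R\,30^{k}e^{-m}.
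\]
We have $30\beta \leq 256K^{-1/2} = (\theta/2)^{8}$ and $\theta/2 < 1/e$. According to which of its two possible values $k$ takes, the first term is at most $(\theta/2)^{4j}$ or at most $e^{-m}$. Further, $30^{k} \leq 30^{m/8+1} \leq 30e^{m/2}$. Hence, $\|M_{\cal I}{\bf F}\|^{4} \leq (\theta/2)^{4j} + 61Re^{-m/2}$. Taking fourth roots and using $(61R)^{1/4} \leq 3R$, we get \eqref{eq:claim}.

We next recall the Hermite decomposition (see, e.g., Chapters $2$ to $5$ in \citet{Jan97}). Every square integrable function $f({\bf G})$ corresponds to a sequence of symmetric tensors ${\bf F}_{j} \in (\R^{N} \otimes \R^{\ell})^{\otimes j} \cong {\cal H}_{j}$, $j \geq 0$, whose coordinates are normalized coefficients of $f$ in the basis of products of Hermite polynomials of total degree $j$. If $h({\bf G})$ corresponds to $({\bf H}_{j})$, then $E(fh) = \sum_{j} \langle {\bf F}_{j},{\bf H}_{j}\rangle$. For an orthogonal ${\bf U}$, the function $f({\bf G}{\bf U})$ corresponds to the tensors $({\bf I} \otimes {\bf U}^{\otimes j}){\bf F}_{j}$. If $f$ does not depend on some column of ${\bf G}$, then all coordinates of ${\bf F}_{j}$ involving that column vanish. The hypercontractive inequality of \citet{Nel73} states that
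\begin{equation}
\sum_{j \geq 0} \theta^{j}\|{\bf F}_{j}\|^{2} \leq (E|f|^{1+\theta})^{2/(1+\theta)}. \label{eq:nelson}
\end{equation}

Let $f$ and $h$ be the indicators of $\{{\bf X} \in B\}$ and $\{{\bf Y} \in A\}$. Replacing ${\bf G}$ by ${\bf G}{\bf U}$ with ${\bf U} \in {\cal O}({\cal I}_{e})$ does not change ${\bf W}_{i}$ for any odd $i$, and so it does not change ${\bf X}$. Thus, ${\bf F}_{j}$ is invariant under ${\cal O}({\cal I}_{e})$. In the same way, ${\bf H}_{j}$ is invariant under ${\cal O}({\cal I}_{o})$. Moreover, ${\bf X}$ does not depend on the columns in $C_{2R}$. So, at any basis vector where ${\bf F}_{j}$ has a nonzero coordinate, each column index lies in a cell $C_{i}$ with $i \in {\cal I}_{e} \cup {\cal I}_{o}$. Such a basis vector is fixed by $M_{{\cal I}_{e}}$ or by $M_{{\cal I}_{o}}$. By the Cauchy--Schwarz inequality and \eqref{eq:claim}, for $j \geq 1$,
\[
|\langle {\bf F}_{j},{\bf H}_{j}\rangle| \leq \|M_{{\cal I}_{e}}{\bf F}_{j}\|\,\|{\bf H}_{j}\| + \|{\bf F}_{j}\|\,\|M_{{\cal I}_{o}}{\bf H}_{j}\| \leq (\theta^{j} + \tau)\|{\bf F}_{j}\|\,\|{\bf H}_{j}\|.
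\]
The resulting bound is trivially true for $j = 0$ as well. Summing over $j$, we obtain
\[
E(fh) \leq \Big(\sum_{j} \theta^{j}\|{\bf F}_{j}\|^{2}\Big)^{1/2}\Big(\sum_{j} \theta^{j}\|{\bf H}_{j}\|^{2}\Big)^{1/2} + \tau\{E(f^{2})E(h^{2})\}^{1/2}.
\]
Since $f$ and $h$ are indicators, an application of \eqref{eq:nelson} to each of them completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We begin by choosing the parameters. The assumption $1 \leq c \leq \gamma q$ implies that $q/c \geq 3000$ and $N \geq 2^{3000}$. Put
\[
R = \lceil 5c \rceil, \qquad K = \lfloor 2^{q/(4R)} \rfloor, \qquad m = \lfloor N^{1/2} \rfloor.
\]
Then, $K^{2R} \leq 2^{q/2} \leq \min\{2^{p},N^{1/2}\}$, and so $mK^{2R} \leq N$. Since $R \leq 6c$, we have $K \geq 2^{q/(24c)-1} > 98$ and
\begin{equation}
\frac{1}{8\theta} = \frac{K^{1/16}}{32} \geq 2^{q/(384c)-6} \geq 2^{\gamma q/c} \geq 2. \label{eq:theta}
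\end{equation}
Thus, Theorems \ref{thm1} and \ref{thm2} both apply.

Round each entry of ${\bf X}$ and ${\bf Y}$ to the nearest multiple of $1/(100N^{2})$, and keep the same names for the rounded matrices. They take finitely many values, and their entries have $O(\log N)$ bits. Theorem \ref{thm2} remains true, because each matrix has been replaced by a function of itself. Rounding moves a matrix by at most $1/200$ in every Schatten norm, and $r_{0} \geq 1$. Let $r = 1.01r_{0}$. Since $(R/4 - 0.01)r_{0} > cr$, Theorem \ref{thm1} gives
\begin{equation}
\|{\bf Y} - {\bf X}\|_{p} \leq r \ \mbox{ almost surely}, \qquad P(\|{\bf Y} - {\bf X}'\|_{p} \leq cr) \leq 2e^{-m}. \label{eq:nearfar}
\end{equation}

Let $\mu$ and $\nu$ be the laws of ${\bf X}$ and ${\bf Y}$, and let $\kappa({\bf x},A) = P({\bf Y} \in A \mid {\bf X} = {\bf x})$. Put $L = n^{\delta}/100 > 1$. We say that a set $A$ of queries {\it exposes} ${\bf x}$ if $\kappa({\bf x},A) > L\nu(A)$. For a fixed $A$, let $B$ be the set of points that it exposes, and let $z = P({\bf X} \in B,{\bf Y} \in A)$. Then, $z \geq L\mu(B)\nu(A)$, and Theorem \ref{thm2} yields $z \leq (z/L)^{1/(1+\theta)} + \tau$. If $z > 2\tau$, this forces $z^{\theta} \leq 2^{1+\theta}/L \leq 4/L$. Hence, for every fixed $A$,
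\begin{equation}
E[\kappa({\bf X},A)1\{A \mbox{ exposes } {\bf X}\}] \leq \eta, \quad \mbox{where } \eta = 2\tau + (4/L)^{1/\theta}. \label{eq:expose}
\end{equation}

Consider a scheme as in the theorem. Take the data ${\bf X}_{1},\ldots,{\bf X}_{n}$ to be independent with law $\mu$, choose an index $I$ uniformly at random, and draw the query from $\kappa({\bf X}_{I},\cdot)$. The query has law $\nu$, and given $I$, it is independent of the other data points. By \eqref{eq:nearfar}, it is within distance $r$ of ${\bf X}_{I}$, and outside an event of probability $2ne^{-m}$, no other data point is within distance $cr$ of it. Therefore, if ${\cal E}$ is the event that the query visits a leaf holding $I$, then
\begin{equation}
P({\cal E}) \geq 2/3 - 2ne^{-m}. \label{eq:lower}
\end{equation}

To bound $P({\cal E})$ from above, fix the random seed. For a possible transcript $\sigma$, let $A_{\sigma}$ be the set of queries for which the rule selects every child number along $\sigma$. For $1 \leq j \leq S$, let $A_{\sigma,j} \subseteq A_{\sigma}$ consist of those queries for which the rule then selects the child number $j$. These sets do not depend on the data. Define
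\[
\phi_{\sigma}({\bf x}) = \min\Big\{L\nu(A_{\sigma}), \ \sum_{j=1}^{S} \kappa({\bf x},A_{\sigma,j})1\{A_{\sigma,j} \mbox{ exposes } {\bf x}\}\Big\}.
\]
By \eqref{eq:expose}, $E\{\phi_{\sigma}({\bf X})\} \leq S\eta$. For a random variable $Z$ with values in $[0,a]$, we have $E(e^{Z/a}) \leq \exp\{2E(Z)/a\}$. Using this with $a = L\nu(A_{\sigma})$, independence and Markov's inequality, we see that
\begin{equation}
\sum_{i=1}^{n} \phi_{\sigma}({\bf X}_{i}) \leq 2nS\eta + (b+5)L\nu(A_{\sigma}) \label{eq:uniform}
\end{equation}
fails with probability at most $e^{-b-5}$. If $\nu(A_{\sigma}) = 0$, it holds trivially. There are fewer than $2^{b+1}$ transcripts. So, with probability at least $1 - 2e^{-5} > 0.98$, the dataset satisfies \eqref{eq:uniform} for all $\sigma$ simultaneously.

Fix such a dataset together with its tree. Let $A_{v}$ be the set of queries that visit the node $v$, and let $\sigma(v)$ be the transcript of an internal node $v$. Then, $A_{v} = A_{\sigma(v)}$, and the $j$th child $v'$ of $v$ has $A_{v'} = A_{\sigma(v),j}$. The set of all queries, which belongs to the root, exposes no point. Consequently, if ${\cal E}$ occurs, at least one of the following events occurs.
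\begin{itemize}
\item[(i)] The query visits a leaf $v$ holding $I$, and $A_{v}$ does not expose ${\bf X}_{I}$.
\item[(ii)] The query visits an internal node $v$ and a child $v'$ of $v$ such that $A_{v'}$ exposes ${\bf X}_{I}$ while $A_{v}$ does not.
\end{itemize}
For a given leaf $v$ holding the index $i$, the probability of (i) is zero if $A_{v}$ exposes ${\bf X}_{i}$, and it is $\kappa({\bf X}_{i},A_{v})/n \leq L\nu(A_{v})/n$ otherwise. Next, consider a given internal node $v$, and condition on $I = i$. The probability of (ii) is zero if $A_{v}$ exposes ${\bf X}_{i}$, and it is at most $\kappa({\bf X}_{i},A_{v}) \leq L\nu(A_{v})$ otherwise. By a union bound over the children, it is also at most the sum appearing in the definition of $\phi_{\sigma(v)}({\bf X}_{i})$. Thus, it is at most $\phi_{\sigma(v)}({\bf X}_{i})$. Averaging over $i$, applying \eqref{eq:uniform} and summing over the nodes, we find that the conditional probability of ${\cal E}$ is at most
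\[
2S^{2}\eta + \frac{(b+5)L}{n}\sum_{v} \nu(A_{v}).
\]
The last sum is the expected number of nodes visited by a query drawn from $\nu$ independently of the data. By \eqref{eq:nearfar}, such a query is farther than $cr$ from all the data points outside an event of probability $2ne^{-m}$. So, the expectation of this sum over the data and the seed is at most $t + 2nSe^{-m}$, and we conclude that
\begin{equation}
P({\cal E}) \leq 0.02 + 2S^{2}\eta + \frac{(b+5)L}{n}(t + 2nSe^{-m}). \label{eq:upper}
\end{equation}

Suppose now that $\log S < \delta 2^{\gamma q/c}\log n$. Then, both $\log S$ and $\log n$ are at most $N^{\gamma + 1/3} \leq m/100$. Since $R \leq m$ and $m \geq 2^{1500}$, it follows that $2nSe^{-m} \leq 0.01$ and $S^{2}\tau \leq 0.001$. By \eqref{eq:theta}, we also have $S \leq n^{\delta/(8\theta)}$. The assumption $n^{\delta} \geq 400^{2}$ gives $4/L \leq n^{-\delta/2}$, and hence $S^{2}(4/L)^{1/\theta} \leq n^{-\delta/(4\theta)} \leq n^{-\delta} \leq 0.001$. Thus, $2S^{2}\eta \leq 0.01$. The last term in \eqref{eq:upper} is at most $12btL/n \leq 0.12$. So, $P({\cal E}) \leq 0.15$, which contradicts \eqref{eq:lower}.
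\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
We may assume that $s \geq 2$ and that the algorithm makes exactly $T$ probes, where $1 \leq T < n^{1/10}$. Include its random choices in the seed. Form the complete $s$-ary tree of depth $T$, give the root an empty label, and label the $j$th child of each node by the content of the $j$th memory cell. To each node at depth $T$, attach $n$ leaves holding the indices $1,\ldots,n$. The rule selects the child corresponding to the next probe, and finally the leaf corresponding to the answer. This is a search tree scheme with $S \leq 2ns^{T}$, $t = T+2$ and $b = O\{T(w + \log s)\}$. For $n \geq n_{0}(C)$, we have $bt \leq n^{1/2}$. Theorem \ref{thm3} with $\delta = 1/2$ gives
\[
2^{\gamma q/c - 1}\log n \leq \log(2n) + CT\log n \leq (C+2)T\log n,
\]
which is the asserted bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5}]
(a) Let $q = \min\{p,\log_{2} N\}$. If $c > \gamma q$, there is nothing to prove, because $\log_{2}(2C/\delta) \geq 1$. Otherwise, Theorem \ref{thm3} gives $\delta 2^{\gamma q/c} \leq C$, and so $\gamma q/c \leq \log_{2}(C/\delta)$.

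(b) Let $N$ be the largest integer with $N(N+1)/2 \leq d$, and take any norm on $\R^{d}$ that contains ${\cal S}_{\infty}^{N}$ isometrically. For large $d$, we have $N \geq d^{1/2}$. Hence, $\exp(d^{1/6}) \leq \exp(N^{1/3})$ and $\log_{2} N \geq (\log_{2} d)/2$, and the result follows from (a).
\end{proof}

\end{document}
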